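# Rigidity of proper almost-homogeneous domains in flag manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectures of van Limbeek and Zimmer on convex divisible domains: in a flag manifold of a simple Lie group, other than real projective space, every such domain is symmetric. Outside real rank one and the projective spaces, we classify all proper almost-homogeneous domains, without assuming convexity or cocompactness. This list of exceptions is sharp, apart from the circle.

## 1. Introduction

Let $G$ be a connected noncompact simple Lie group with trivial centre, and let $X=G/P$ with $P\ne G$ parabolic. A domain $\Omega\subset X$ is *proper* if it is bounded in an affine chart. It is *convex* if it is bounded and convex in some affine chart, in exponential coordinates. Let $H$ be its stabilizer in $G$. The domain is *divisible* if a discrete subgroup of $H$ acts cocompactly on it. It is *almost-homogeneous* if every boundary point is a limit of points $h_no_n$, with $h_n\in H$ and $o_n$ in a compact subset of $\Omega$. Divisible domains are almost-homogeneous.

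If $P$ has abelian unipotent radical, $X$ is called a *Nagano space*. Then $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$ and $\mathfrak p=\mathfrak g_0\oplus\mathfrak g_1$. Let $\kappa$ be a Cartan involution reversing the grading. The connected group with Lie algebra
$$\mathfrak g_0^\kappa\oplus\{Y-\kappa Y:Y\in\mathfrak g_{-1}\}\tag{1}$$
has an open orbit through the base point. This orbit is a proper domain and a model of the noncompact symmetric space dual to $X$ [N]. We call its translates *standard*. In a Grassmannian, these are the translates of the unit ball for the operator norm.

Real projective space contains many nonsymmetric convex divisible domains. Van Limbeek and Zimmer conjectured that $\mathrm{Gr}_p(\mathbb K^{p+q})$ contains none when $p,q>1$ [LZ, Conj. 1.7]. Zimmer conjectured that convex divisible domains are homogeneous in every $X$ other than real projective space [Z2, Conj. 2.6]. Galiay conjectured that, outside real projective spaces and conformal spheres, all proper almost-homogeneous domains are standard [G3, Conj. 1.9].

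**Previous results.**

- Frankel [F] settled convex divisible domains in the complex case.
- Van Limbeek and Zimmer [LZ] settled convex divisible domains in $\mathrm{Gr}_p(\mathbb R^{2p})$.
- Zimmer treated domains with $C^1$ boundary in complex and quaternionic projective space [Z1]. He excluded cocompact actions on proper domains when $P$ is not maximal [Z2].
- Proper almost-homogeneous domains were classified in Shilov boundaries of tube type by Galiay [G1], and in Einstein universes by Chalumeau and Galiay [CG].

The 2026 paper [G3] lists the Grassmannians $\mathrm{Gr}_p(\mathbb R^n)$, $2\le p\le n-2$, as open for proper divisible domains. It also announces work with Tholozan on divisible domains in complex Nagano spaces.

**New results.** Call $X$ *exceptional* if $G$ has real rank one, or if $X$ is a projective space over $\mathbb R,\mathbb C,\mathbb H$ or $\mathbb O$ and $G$ is the identity component of its collineation group.

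**Theorem A.** *If $X$ is not exceptional and $\Omega\subset X$ is a proper almost-homogeneous domain, then $X$ is a Nagano space and $\Omega$ is standard.*

**Theorem B.** *The same conclusion holds for convex almost-homogeneous domains in every $X$, except real projective space with its projective group. In particular, [LZ, Conj. 1.7] and [Z2, Conj. 2.6] are true.*

**Proposition C.** *Every exceptional $X$ other than $\mathbb{RP}^1$ contains a proper almost-homogeneous domain that is not standard.*

Thus Galiay's conjecture holds in every non-exceptional space and fails in the exceptional spaces it covers. We do not classify non-convex divisible domains in exceptional spaces.

**Method.** We start from the idea behind Galiay's theorem on transverse groups [G2, Thm 1.2]. Limit points of $H$ define Schubert varieties that avoid $\Omega$. This forces a symmetry on triples of limit points, which in the Hermitian case says that their Maslov index vanishes. We apply this idea to limit flags of arbitrary type. The resulting symmetry is the vanishing of the Cartan 3-form on triples of boundary normals, and this determines $\Omega$.

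## 2. Preliminaries

Let $B$ be the Killing form, $\kappa$ a Cartan involution, $\mathfrak a$ a Cartan subspace and $W$ the Weyl group. Fix positive restricted roots, with highest root $\theta$. Put $A=\exp\mathfrak a$, $\mathfrak n=\bigoplus_{\beta>0}\mathfrak g_\beta$, $N=\exp\mathfrak n$ and $m=\dim\mathfrak g_\theta$. Coroots are written $\beta^\vee\in\mathfrak a$. The *long* roots are those in $W\theta$.

For $\lambda\in\mathfrak a$, let $[\lambda]$ be the parabolic subalgebra spanned by the nonnegative eigenspaces of $\operatorname{ad}\lambda$. Write $X=G\cdot[E]$ and $X^*=G\cdot[-E]$, where each simple root is $0$ or $1$ on $E$. Let $\mathfrak g_j$ be the eigenspaces of $\operatorname{ad}E$. The chart $\mathbb A_\xi$ consists of the points transverse to $\xi\in X^*$. The Killing form identifies $T_x^*X$ with the nilradical $\mathfrak n_x$ of $x$.

We use the following standard facts. The first two come from the Bruhat decomposition, and also hold with $X$ and $X^*$ exchanged.

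**(F1)** Any two parabolic subalgebras can be moved simultaneously to the form $[\lambda],[\lambda']$. The $A$-fixed points of $X$ are the $[\lambda]$ with $\lambda\in WE$. Every $N$-orbit contains one, and so does every nonempty compact $A$-invariant set. The chart $\mathbb A_{[-\lambda]}$ is the basin of attraction of $[\lambda]$ under $\exp(t\lambda)$.

**(F2)** The stabilizer of a proper parabolic $\tau$ has one closed orbit $X_\tau$ and one open dense orbit $U_\tau$ in $X$. They are disjoint. The set $X_\tau$ is a connected real algebraic manifold, fixed pointwise by the unipotent radical $N_\tau$. A point lies in $U_\tau$ if and only if it is transverse to some point of $X^*_\tau$. The set $X_{[\mu]}$ is the attracting fixed set of $\exp(t\mu)$, with basin $U_{[-\mu]}=N_{[-\mu]}X_{[\mu]}$. Its $A$-fixed points are the maximizers of $B(\cdot,\mu)$ on $WE$.

**(F3)** [GGKW] There are an irreducible representation $V$ of $\mathfrak g$ and equivariant embeddings $y\mapsto\mathbb Rv_y$ of $X$ in $\mathbb P(V)$ and $\xi\mapsto\mathbb Rf_\xi$ of $X^*$ in $\mathbb P(V^*)$. Here $v_{[E]}$ is a highest weight vector, and $y$ is transverse to $\xi$ exactly when $f_\xi(v_y)\neq0$.

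**(F4)** [Z2] The stabilizer of a proper domain in a flag manifold is closed and acts properly on the domain.

From now on $\Omega$ is proper and almost-homogeneous, and $\overline\Omega\subset\mathbb A_{\xi_0}$. Its dual $\Omega^*=\{\xi:\Omega\subset\mathbb A_\xi\}$ is a compact $H$-invariant neighbourhood of $\xi_0$.

A *normal* at $x\in\partial\Omega$ is a nonzero covector $\eta=d\varphi_x\in\mathfrak n_x$, where $\varphi$ is smooth, $\varphi(x)=0$, and $\{\varphi>0\}\subset\Omega$ near $x$. Points with a normal are dense in $\partial\Omega$, as one sees by taking nearest boundary points.

**(F5)** (Bony [Bo, Thm 2.1]) The flow of a smooth vector field annihilated by all normals preserves $\Omega$.

The converse is immediate. So if $\mathfrak q\subset\mathfrak g$ is the real span of all normals, the Lie algebra of $H$ is
$$\mathfrak h=\mathfrak q^\perp.\tag{2}$$

## 3. Normals are long root vectors

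**Lemma 1.** *Let $y=\lim h_no_n\in\partial\Omega$ be as in the definition of almost-homogeneity. After passing to a subsequence, there is a proper parabolic $\tau$ such that:*

(a) *$y\in X_\tau$, and $\partial\Omega$ contains a neighbourhood of $y$ in $X_\tau$;*

(b) *$\Omega\subset U_\tau$, the set $\Omega^*\cap X_\tau^*$ has nonempty interior in $X^*_\tau$, and $h_n\xi_0$ converges to a point of this set;*

(c) *if $\xi\in\Omega^*$ is not transverse to $y$, then it is transverse to no point of $X_\tau$.*

*Proof.* Use the Cartan decomposition, pass to a subsequence and absorb bounded factors. We get $o_n\to o\in\Omega$ and $h_n=k_n\exp(\mu_n)l_n$, where $k_n\to k$ and $l_n\to l$ in $G$, and each simple root either vanishes on all $\mu_n$ or tends to $+\infty$. Choose a dominant $\mu$ killed exactly by the simple roots of the first kind. Then $\mu\ne0$, since $H$ is closed and $y\notin\Omega$. Put $\tau=k[\mu]$ and $\tau'=l^{-1}[-\mu]$.

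On $U_{\tau'}$, the maps $h_n$ converge locally uniformly to a submersion $\Phi$ onto $X_\tau$. On $U_\tau$, the maps $h_n^{-1}$ converge to a submersion onto $X_{\tau'}$. The same holds in $X^*$. The open orbits are dense, so $\Omega^*$ contains nonempty open subsets of $X^*_\tau$ and $X^*_{\tau'}$, and $\overline\Omega$ meets $X_{\tau'}$. By (F2), $\Omega\subset U_\tau\cap U_{\tau'}$ and $\xi_0\in U^*_{\tau'}$. This proves (b). It also proves (a), with neighbourhood $\Phi(\Omega)$.

For (c) we use the estimate behind Zimmer's Carathéodory metric [Z2]. Put $\rho(y,\xi)=|f_\xi(v_y)|$, using unit vectors. For fixed $o'\in\Omega$, the cross-ratio
$$\frac{\rho(o',\xi)\,\rho(o_n,\xi')}{\rho(o_n,\xi)\,\rho(o',\xi')}$$
is bounded uniformly in $n$ and in $\xi,\xi'\in\Omega^*$. Cross-ratios are $G$-invariant, and $\rho(\cdot,\xi_0)$ is bounded away from $0$ on $\Omega$. Hence $\rho(h_no',\xi)\le C\rho(h_no_n,\xi)$ for $\xi\in\Omega^*$. If $f_\xi$ vanishes at $y$, it therefore vanishes on $\Phi(\Omega)$, and by analyticity on $X_\tau$. ∎

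**Lemma 2.** *Let $\eta$ be a normal at $x=[\lambda]$, and suppose $\xi=[\lambda']\in\Omega^*$ is not transverse to $x$. Then $\eta$ lies in the sum of the $\mathfrak g_\beta$ with $\beta(\lambda)>0$ and $s_\beta\lambda=-\lambda'$.*

*Proof.* Let $\beta(\lambda)>0$, and let $G_\beta$ be the rank-one subgroup attached to $\beta$. The sphere $G_\beta x$ is $A$-invariant, and its only $A$-fixed points are $[\lambda]$ and $[s_\beta\lambda]$. If it meets $\mathbb A_\xi$, it contains $[-\lambda']$ by (F1). So unless $s_\beta\lambda=-\lambda'$, it avoids $\Omega$. In that case $\eta$ vanishes on its tangent space, so $B(\eta,\mathfrak g_{-\beta})=0$. ∎

**Proposition 3.** *Suppose $G$ has real rank at least $2$. Then every normal is a translate of an element of $\mathfrak g_\theta\subset T^*_{[E]}X$. Moreover $\theta(E)=1$, so $X$ is a Nagano space.*

*Proof.* Let $\eta$ be a normal at $x$, and take $\tau$ from Lemma 1. After translating, $x=[E]$ and $\tau=[\mu]$ with $\mu$ dominant. Let $N[\lambda']$ be the open dense $N$-orbit in $X_\tau^*$. Then $u[\lambda']\in\Omega^*$ for $u$ in a nonempty open subset of $N$, and none of these points is transverse to $x$.

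Let $\mathfrak s$ be the sum of root spaces in Lemma 2. All its roots lie on one ray, that of $B(E+\lambda',\cdot)$. Applying Lemma 2 to $u^{-1}\Omega$ gives $\operatorname{Ad}(u^{-1})\eta\in\mathfrak s$. By analyticity this holds for all $u\in N$. So $\mathfrak s$ contains the $\mathfrak n$-module generated by $\eta$.

This module contains a nonzero vector killed by $\mathfrak n$, and such vectors lie in $\mathfrak g_\theta$. The ray is therefore that of $\theta$. No simple root $\delta$ is proportional to $\theta$, so $[\mathfrak g_\delta,\eta]\subset\mathfrak s$ forces $[\mathfrak g_\delta,\eta]=0$. The simple root spaces generate $\mathfrak n$, so $\eta\in\mathfrak g_\theta$.

If $\theta(E)\ge2$, every normal annihilates the invariant distribution defined by $\mathfrak g_{-1}$. This distribution is bracket generating. Then (F5) and Chow's theorem give $\Omega=X$, a contradiction. ∎

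Until the end of §7, $G$ has real rank at least $2$. Exactly one simple root $\alpha$ has $\alpha(E)=1$. Its coefficient in $\theta$ is $1$, so $\alpha$ is long and the root system is reduced. All roots take values in $\{0,\pm1\}$ on $WE$.

A *root flag* is a translate $\zeta$ of $[\theta^\vee]$. Let $\mathfrak z_\zeta$ be the corresponding translate of $\mathfrak g_\theta$. We identify a long root $\beta$ with the root flag $[\beta^\vee]$. By (F1), each nonzero element of $\mathfrak z_\zeta$ determines $\zeta$, and $B(\mathfrak z_\zeta,\mathfrak z_{\zeta'})\neq0$ exactly when $\zeta$ and $\zeta'$ are opposite. If $z\in X_\zeta$, then $\mathfrak z_\zeta\subset\mathfrak n_z$.

By Proposition 3, a normal $\eta$ at $x$ lies in some $\mathfrak z_\zeta$ with $x\in X_\zeta$. We call $\zeta$ a *normal flag*. It satisfies:
$$\text{every }\xi\in\Omega^*\text{ not transverse to }x\text{ lies in }X_\zeta^*.\tag{3}$$
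Indeed, Lemma 2 gives $\eta\in\mathfrak g_\beta$ with $\beta(\lambda')=1$. The root $\beta$ is long, because the $\mathfrak{sl}_2$-triples with nilpotent element $\eta$ are conjugate. So $\zeta=\beta$ and $\xi\in X_\beta^*$.

## 4. A criterion for being standard

**Proposition 4.** *If $B(\eta_1,[\eta_2,\eta_3])=0$ for all normals $\eta_1,\eta_2,\eta_3$, then $\Omega$ is standard.*

*Proof.* By (2), the hypothesis says $[\mathfrak q,\mathfrak q]\subset\mathfrak h$. We also have $[\mathfrak h,\mathfrak q]\subset\mathfrak q$.

*Transitivity.* For $x\in\Omega$, let $\xi(x)$ be the barycentre of $\Omega^*$ in the affine chart of points transverse to $x$. Let $E_x\in\mathfrak g$ be the grading element of the pair $(x,\xi(x))$. It depends smoothly on $x$.

Normalize so that $x=[E]$ and $\xi(x)=[-E]$, and identify the chart with $\mathfrak g_1$. The vector field of $Y=Y_1+Y_0+Y_{-1}$ is
$$w\mapsto Y_1+[Y_0,w]+\tfrac12[w,[w,Y_{-1}]].$$
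Its divergence is $\frac12B(E,Y)$ plus a linear function of $w$. If $Y\in\mathfrak h$, the flow preserves $\Omega^*$, so the divergence has integral zero over $\Omega^*$. Hence $B(E,Y)=0$. This shows that $E_x\in\mathfrak q$ for every $x\in\Omega$.

Differentiating $E_x$ in a direction $Y\in\mathfrak g_{-1}$ gives an element $Y-Y'\in\mathfrak q$ with $Y'\in\mathfrak g_1$. Then $Y+Y'=[Y-Y',E]\in\mathfrak h$. So all orbits of the identity component $H^0$ in $\Omega$ are open, and $H^0$ is transitive.

*Splitting.* The space $\mathfrak r=\mathfrak h\cap\mathfrak q$ is totally isotropic and is normalized by $\mathfrak h+\mathfrak q=\mathfrak r^\perp$. In particular it is graded by $E$. By (F4), $B$ is negative definite on $\mathfrak h\cap(\mathfrak g_0+\mathfrak g_1)$. Hence $\mathfrak r\subset\mathfrak g_{-1}$, and so $\mathfrak g_0\subset\mathfrak r^\perp$ normalizes $\mathfrak r$. The $\mathfrak g_0$-module $\mathfrak g_{-1}$ is irreducible, and $\mathfrak r=\mathfrak g_{-1}$ would make $\Omega$ dense. Thus $\mathfrak r=0$. So $\mathfrak h$ is the fixed algebra of an involution $\sigma$ with $\sigma E=-E$.

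*Identification.* The Cartan involutions with $\kappa E=-E$ form a convex $\sigma$-invariant subset of the symmetric space. Choose one that commutes with $\sigma$, and put $\epsilon=\sigma\kappa$. Since $B$ is negative definite on $\mathfrak h\cap\mathfrak g_0$, the involution $\epsilon$ fixes the $(-1)$-eigenspace of $\kappa$ in $\mathfrak g_0$. Choose $\mathfrak a\ni E$ in that eigenspace. Then $\epsilon$ preserves the root spaces, and is the identity on $\mathfrak g_{\pm\delta}$ for every simple $\delta\ne\alpha$.

Take $\delta$ adjacent to $\alpha$ and an eigenvector $Z'\in\mathfrak g_{\alpha+\delta}$ of $\epsilon$. As $(\alpha+\delta)(\alpha^\vee)=1$, the map $Z\mapsto[Z,Z']$ embeds $\mathfrak g_{-\alpha}$ in $\mathfrak g_\delta$. So $\epsilon$ is a scalar on $\mathfrak g_{\pm\alpha}$. If the scalar were $1$, then $\sigma=\kappa$ and $H^0$ would be transitive on $X$. So it is $-1$, and $\mathfrak h$ is the algebra (1). ∎

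The stabilizer of the root flag $\theta$ acts on $\mathfrak g_\theta$ by similarities of $|Z|^2=-B(Z,\kappa Z)$. So each nonzero $\eta\in\mathfrak z_\zeta$ has a well-defined orthogonal hyperplane $\mathfrak i(\eta)\subset\mathfrak z_\zeta$.

**Corollary 5.** *If $m\geq2$ and $\mathfrak i(\eta)\subset\mathfrak h$ for every normal $\eta$, then $\Omega$ is standard.*

*Proof.* It suffices to show that $[\eta,\eta']\in[\mathfrak i(\eta),\mathfrak i(\eta')]$ for any two normals. By (F1), assume $\eta\in\mathfrak g_\beta$ and $\eta'\in\mathfrak g_{\beta'}$. The bracket vanishes unless $\beta+\beta'$ is zero or a root.

If $\beta'=-\beta$, then (2) shows that $\eta'$ is proportional to $\kappa\eta$. So $[\eta,\eta']\in\mathbb R\beta^\vee=\mathbb R[Z,\kappa Z]$ for any nonzero $Z\in\mathfrak i(\eta)$, and $\kappa Z\in\mathfrak i(\eta')$.

If $\beta+\beta'$ is a root, it is long and $\beta-\beta'$ is not a root. The Jacobi identity then gives $|[Z,Z']|=c|Z||Z'|$ on $\mathfrak g_\beta\times\mathfrak g_{\beta'}$, with $c>0$. Given a nonzero $Z\in\mathfrak i(\eta)$, we can therefore solve $[Z,Z']=[\eta,\eta']$ for $Z'$. By polarization, $|Z|^2\langle Z',\eta'\rangle=\langle\eta,Z\rangle|\eta'|^2=0$. So $Z'\in\mathfrak i(\eta')$. ∎

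## 5. Projecting the domain to its boundary

Outside type $A$, exactly one simple root is not orthogonal to $\theta$, and its coefficient in $\theta$ is $2$. In type $A$, the simple roots not orthogonal to $\theta$ are the two end nodes, which give the projective spaces. **In §§5–7, $X$ is not exceptional.** Thus $\alpha\perp\theta$.

Let $\zeta,\zeta'$ be opposite root flags. Then $\mathfrak z_\zeta$ and $\mathfrak z_{\zeta'}$ generate a copy of $\mathfrak{so}(m+1,1)$. Let $G_{\zeta\zeta'}$ be the corresponding group. Its orbit $S=G_{\zeta\zeta'}\zeta$ is a conformal $m$-sphere of pairwise opposite root flags.

The stabilizer of $\zeta$ in $G_{\zeta\zeta'}$ acts trivially on $X_\zeta$. Indeed, for the pair $\pm\theta$, it fixes $[E]$ and commutes with the root groups orthogonal to $\theta$, and these generate a group transitive on $X_\theta$. Hence
$$\bigcup_{s\in S}X_s\cong S\times X_\zeta,\tag{4}$$
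with $G_{\zeta\zeta'}$ acting on the first factor.

For $z\in U_\zeta=N_\zeta X_{\zeta'}$, put
$$\pi_\zeta(z)=\lim_{t\to\infty}\exp(tZ)z,\qquad 0\neq Z\in\mathfrak z_\zeta.$$
By (4), this limit exists and is independent of $Z$. The map $\pi_\zeta:U_\zeta\to X_\zeta$ is a submersion whose fibres are the $N_\zeta$-orbits. In (4) we have $\pi_s(s',y)=(s,y)$ for $s'\ne s$. In particular $\pi_\zeta:X_{\zeta'}\to X_\zeta$ is a bijection with inverse $\pi_{\zeta'}$, and is induced by an element of $G$.

**Lemma 6.** *Let $\zeta,\zeta'$ be any root flags.*

(a) *If $X_\zeta\subset X_{\zeta'}$ or $X^*_\zeta\subset X^*_{\zeta'}$, then $\zeta=\zeta'$. If $X_\zeta\subset U_{\zeta'}$, the flags are opposite.*

(b) *$X_\zeta$ meets $U_{\zeta'}$ if and only if $X_{\zeta'}$ meets $U_\zeta$.*

(c) *If $z\in X_\zeta\cap U_{\zeta'}$ and $\pi_{\zeta'}(z)\in U_\zeta$, the flags are opposite.*

(d) *Let $\tau$ be a proper parabolic. If $z\in U_\zeta\cap U_\tau$ and $\pi_\zeta(z)\in X_\tau$, there is a family of root flags $\zeta_i$ with $X_\tau=\bigcup X_{\zeta_i}$ and $X^*_\tau=\bigcup X^*_{\zeta_i}$.*

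*Proof.* Let $\Delta_0$ be the set of simple roots orthogonal to $\theta$, and $W_0$ the group generated by their reflections. Let $J$ be the component of $\Delta_0$ containing $\alpha$. The $A$-fixed points of $X_\theta$ correspond to
$$\mathcal V=\{\lambda\in WE:\theta(\lambda)=1\}=W_0E.$$

We claim that a long root $\beta$ with $\beta(\theta^\vee)=1$ satisfies $\beta(\mathcal V)=\{0,1\}$. The value $-1$ is impossible, since $\theta-\beta$ is a root. Differences of elements of $\mathcal V$ span the same space as the coroots of $J$. So if $\beta$ is constant on $\mathcal V$, then $\beta\perp J$.

In that case, move $\beta$ by $W_0$ so that $\langle\beta,\delta\rangle\le0$ for all $\delta\in\Delta_0$. Now $\beta$ is a simple root $\delta_1\notin\Delta_0$ plus a nonnegative combination of $\Delta_0$. So $|\beta|^2\le\langle\beta,\delta_1\rangle$, and $\beta=\delta_1$ because $\beta$ is long. But $\delta_1$ is adjacent to $J$, by the first paragraph of this section and connectedness of the Dynkin diagram. This proves the claim.

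For (a)–(c), take $\zeta=\theta$ and $\zeta'=\beta$.

(a) If $\beta\perp\theta$, then $s_\beta$ preserves $\mathcal V$, so $\beta(\mathcal V)$ is symmetric about $0$. Together with the claim, this shows that $\beta\equiv1$ on $\mathcal V$ only for $\beta=\theta$, and $\beta\equiv-1$ only for $\beta=-\theta$. The same argument applies to $X^*$.

(b) By flowing along $-\beta^\vee$ and using (F1), we see that $X_\theta$ meets $U_\beta$ exactly when some $\lambda\in WE$ has $\theta(\lambda)=1$ and $\beta(\lambda)=-1$. Such a $\lambda$ exists if $\langle\beta,\theta\rangle<0$, and does not exist if $\langle\beta,\theta\rangle>0$. If $\beta\perp\theta$, then $s_\theta s_\beta$ exchanges this condition with the reversed one.

(c) Flowing $z$ along $-\beta^\vee$ does not change $\pi_\beta(z)$, so assume $z\in X_\theta\cap X_{-\beta}$. Then $\pi_\beta(z)\in U_\theta$ is fixed by $\exp(t\theta^\vee)$, so it lies in $X_{-\theta}$. The set of $z\in X_\theta\cap X_{-\beta}$ with $\pi_\beta(z)\in X_{-\theta}$ is compact and $A$-invariant, so it contains some $[\lambda]$. Then $\theta(\lambda)=1$ and $\theta(\lambda+\beta^\vee)=-1$. Hence $\beta=-\theta$.

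(d) Take $\tau=[\mu]$ with $\mu$ dominant, and put $y=\pi_\zeta(z)$. The highest restricted weight $\chi$ of $V$ is a positive multiple of $B(E,\cdot)$. Put $d=\chi(\theta^\vee)$. By (4), $z=\exp(Y)y$ for a conjugate $Y$ of a long root vector, and $Y^{d+1}=0$ on $V$.

The vector $v_y$ lies in the highest eigenspace of $\mu$, while $v_z$ has a nonzero component in the lowest. Each application of $Y$ lowers eigenvalues by at most $\theta(\mu)$. So the lowest eigenvalue is at least $(\chi-d\theta)(\mu)=(s_\theta\chi)(\mu)$. That is, $E-\theta^\vee$ minimizes $B(\cdot,\mu)$ on $WE$.

For $\lambda\in\mathcal V$ we have $s_\theta\lambda=\lambda-\theta^\vee$ and $B(\lambda,\mu)\le B(E,\mu)$. So every element of $\mathcal V$ is a maximizer, and every element of $s_\theta\mathcal V$ is a minimizer. Taking $N$-orbits gives $X_\theta\subset X_\tau$ and $X^*_\theta\subset X^*_\tau$. Let the $\zeta_i$ be the translates of $\theta$ by the stabilizer of $\tau$. ∎

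**Proposition 7.** *If $\zeta$ is a normal flag, then $\Omega^*$ meets $X_\zeta^*$, so $\Omega\subset U_\zeta$. The set $F_\zeta=\pi_\zeta(\Omega)$ lies in $\partial\Omega$. Every $\xi\in\Omega^*\setminus X_\zeta^*$ is transverse to every point of $F_\zeta$.*

*Proof.* Let $\zeta$ come from a normal $\eta$ at $x$. In (4), $\eta$ is nonzero on the tangent space of $S\times\{x\}$, so this sphere meets $\Omega$. Hence $x\in\pi_\zeta(\Omega\cap U_\zeta)$.

Let $y$ be any point of $\partial\Omega\cap\pi_\zeta(\Omega\cap U_\zeta)$. Take $\tau$ from Lemma 1 at $y$, and $\zeta_i$ from Lemma 6(d). We claim that
$$X_\tau=X_\zeta\quad\text{and}\quad X^*_\tau=X^*_\zeta.$$
It suffices to show that no point of $X^*_\tau$ is transverse to $x$. For then (3) and Lemma 1(b) put an open subset of $X_\tau^*$, hence all of it, inside $X_\zeta^*$. Every $\zeta_i$ then equals $\zeta$, by Lemma 6(a).

For $y=x$ this condition holds by (F2). So $\Omega^*$ contains a nonempty open subset of $X^*_\zeta$, and $\Omega\subset U_\zeta$.

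For general $y$, no point of that open subset is transverse to $y\in X_\zeta$. By Lemma 1(c) and analyticity, no point of $X_\zeta^*$ is transverse to a point of $X_\tau$. So each $X_{\zeta_i}$ misses $U_\zeta$. By Lemma 6(b), $x$ lies in no $U_{\zeta_i}$, which is the required condition.

By the claim and Lemma 1(a), $F_\zeta\cap\partial\Omega$ is open in the connected set $F_\zeta$. It is also closed and nonempty, so it equals $F_\zeta$. The last assertion follows from the claim, Lemma 1(c) and (3). ∎

## 6. Proof of Theorem A when $m=1$

We first record identities that hold both when $m=1$, with $\mathbb K=\mathbb R$, and when $\mathfrak g$ is complex, with $\mathbb K=\mathbb C$.

In these cases $\theta^\vee$ is the coroot of the highest root of $\mathfrak g\otimes_{\mathbb K}\mathbb C$. In (F3) we may use the fundamental representation $V$ over $\mathbb K$ attached to $P$, on which $\theta^\vee$ has eigenvalues in $\{0,\pm1\}$. (For $\mathbb K=\mathbb R$, the complex fundamental representation is self-conjugate. An antilinear intertwiner preserves the unique $\mathfrak p$-stable line, so it has positive square and gives a real form.)

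Every nonzero $\eta\in\mathfrak z_\zeta$ then acts on $V$ with $\eta^2=0$. We have $y\in U_\zeta$ exactly when $\eta v_y\ne0$, and in that case $\eta v_y$ represents $\pi_\zeta(y)$. For a suitable multiple $b$ of the $\mathbb K$-bilinear Killing form, $[\eta,[\eta,Y]]=-2b(\eta,Y)\eta$ for all $Y\in\mathfrak g$. As operators on $V$, this reads
$$\eta Y\eta=b(\eta,Y)\,\eta.$$

Given nonzero $\eta_i\in\mathfrak z_{\zeta_i}$ for $i=1,2,3$, put $V_i=\eta_iV$ and $b_{ij}=b(\eta_i,\eta_j)$. Define operators on $V_1$ by
$$T=\eta_1\eta_2\eta_3,\qquad T'=\eta_1\eta_3\eta_2.$$
The identity above shows that $T-T'$ and $TT'$ are scalars:
$$T-T'=c:=b(\eta_1,[\eta_2,\eta_3]),\qquad TT'=b_{12}b_{23}b_{13}.\tag{5}$$
Moreover,
$$T\text{ is invertible}\iff b_{12}b_{23}b_{13}\ne0.\tag{6}$$
Indeed, if $T$ is invertible, then the three maps $V_1\to V_3\to V_2\to V_1$ are bijective. So $X_{\zeta_1}\subset U_{\zeta_3}$, and likewise for the other two pairs. The flags are then pairwise opposite by Lemma 6(a). The converse follows from (5).

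Now let $m=1$. Normalize $f_{\xi_0}(v_y)=1$ for $y\in\overline\Omega$. These vectors generate a closed convex cone $C$, which spans $V$ and contains no line. If $\eta$ is a normal, Proposition 7 shows that $\eta v_y\in\pm C\setminus\{0\}$ for all $y\in\Omega$. The sign is constant because $\Omega$ is connected. So $\eta$ or $-\eta$ preserves $C$.

Suppose three normals have $c\ne0$. After changing signs and possibly exchanging $\eta_2$ and $\eta_3$, all three preserve $C$ and $c>0$. Then $T$ and $T'$ preserve the cone $C_1=C\cap V_1$. This cone spans $V_1$, since it contains $\eta_1C$. In particular the scalar $TT'$ is nonnegative.

If $TT'=0$, then $cT'w+T'^2w=0$ for $w\in C_1$. Both terms lie in $C_1$, so $T'=0$ and $T=c$.

If $TT'>0$, then $T$ is an automorphism of $C_1$. For $w$ on an extreme ray, $Tw=cw+T'w$ is also on an extreme ray. So $Tw=tw$, where $t$ is the unique positive solution of $t(t-c)=TT'$. The extreme rays span $V_1$, so $T=t$.

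In both cases $T$ and $T'$ are scalars $t>0$ and $t'\ge0$. By (6), all $b_{ij}$ are nonzero. Replace $\eta_3$ by its conjugate $(1+s\eta_2)\eta_3(1-s\eta_2)$. The operators become
$$T=t-sb_{12}b_{23},\qquad T'=t'+sb_{12}b_{23}.$$
For a suitable $s$ we get $T'=0$ and $T=t+t'>0$. This contradicts (5) and (6), which hold for all triples of root flags.

So $c=0$ for all triples of normals, and Proposition 4 applies. ∎

## 7. Proof of Theorem A when $m\ge2$

By the table of restricted root multiplicities [He, Ch. X], there are three cases:

- $\mathfrak g$ is complex;
- $\mathfrak g=\mathfrak{sl}_n(\mathbb H)$ and $X=\mathrm{Gr}_p(\mathbb H^n)$, with $2\le p\le n-2$;
- $\mathfrak g=\mathfrak{sp}(p,p)$ and $X$ is the space of isotropic $p$-planes in $\mathbb H^n$, with $n=2p\ge4$.

In the first case, a *line* is a complex projective line contained in $X\subset\mathbb P(V)$. In the other cases, a line is the set of points of $X$ lying between a given $(p-1)$-plane and a given $(p+1)$-plane. For $\mathfrak{sp}(p,p)$ these must be an isotropic subspace and its orthogonal. No line lies in an affine chart, because a hyperplane meets every projective line and an $(n-p)$-plane meets every $(p+1)$-plane. The spheres $S\times\{y\}$ in (4) are lines.

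Fix opposite root flags, denoted $0$ and $\infty$, with sphere $S$. Let $\zeta$ be a root flag opposite to $\infty$, and let $S_\zeta$ be the set of $s\in S$ opposite to $\zeta$. For $s\in S_\zeta$ define transformations of $X_\infty$ by
$$T_s=\pi_\infty\pi_\zeta\pi_s\quad(s\ne\infty),\qquad T_\infty=\mathrm{id}.$$
These are projectivities in the sense of building theory.

**Lemma 8.** *One of the following holds.*

(i) *Every $T_s$ is the identity, and $X_s\cap U_\zeta=\emptyset$ for $s\in S\setminus S_\zeta$.*

(ii) *A Möbius coordinate $\lambda$ identifies $S_\zeta$ with one of the groups $\mathbb R^m$, $\mathbb C^\times$, $\mathbb H^\times$, $\mathrm{Sp}(1)$, in such a way that $s\mapsto T_s$ is a homomorphism. For a dense set of points of $X_\infty$, the orbit closure is a line. If the group is $\mathbb R^m$, then $T_s$ is a nontrivial unipotent transformation for $s\ne\infty$.*

*Proof. Complex case.* Normalize generators so that $b(\eta_\infty,\eta_0)=b(\eta_\infty,\eta_\zeta)=1$. Let $s\in\mathbb C$ denote the flag $\exp(s\eta_\infty)\cdot0$. On $\eta_\infty V$, the map $T_s$ is induced by $R+s$, where $R=\eta_\infty\eta_\zeta\eta_0$. By (6), $R+s$ is invertible exactly when $s\in S_\zeta$.

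If $R$ is a scalar, then (i) holds: for $s=-R$, the operator $\eta_\zeta$ kills the vectors representing $X_s$. Otherwise $\mathbb C[R]$ is two-dimensional by (5). Then $S_\zeta\cong\mathbb C[R]^\times/\mathbb C^\times$, which is $\mathbb C^\times$ or the unipotent group $\mathbb C$. The orbit closure of $y$ is a line unless $v_y$ is an eigenvector of $R$. Since $X_\infty$ is connected and spans $\eta_\infty V$, this gives (ii).

*Quaternionic cases.* A root flag is a pair $\ell\subset L$ of subspaces of dimensions $1$ and $n-1$, with $L=\ell^\perp$ for $\mathfrak{sp}(p,p)$. For this flag,
$$X_\zeta=\{\ell\subset x\subset L\},\qquad U_\zeta=\{\ell\not\subset x\not\subset L\},\qquad\pi_\zeta(x)=(x\cap L)+\ell.$$
Use coordinates $(t_1,u,t_2)\in\mathbb H\oplus\mathbb H^{n-2}\oplus\mathbb H$ in which
$$\infty=\big((1,0,0)\mathbb H,\ \{t_2=0\}\big),\qquad s=\big((s,0,1)\mathbb H,\ \{t_1=st_2\}\big).$$
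Then, for a vector $a$, a linear form $\phi$ and a scalar $s_0$,
$$\zeta=\big((s_0+\phi(a),a,1)\mathbb H,\ \{t_1=\phi(u)+s_0t_2\}\big).$$
Points of $X_\infty$ correspond to $(p-1)$-planes $y\subset\mathbb H^{n-2}$. Substitution gives
$$S_\zeta=S\setminus\{s_0,\ s_0+\phi(a)\},\qquad T_su=u-a(s-s_0)^{-1}\phi(u).$$

If $a=0$ or $\phi=0$, then (i) holds. Suppose both are nonzero. If $\phi(a)=0$, the parameter $\lambda=(s-s_0)^{-1}$ is additive and $T_s$ is a transvection. If $\phi(a)\ne0$, then $T_s$ fixes $\ker\phi$ and sends $a$ to $a\lambda$, where $\lambda=1-(s-s_0)^{-1}\phi(a)$. This parameter is multiplicative.

For $\mathfrak{sl}_n(\mathbb H)$ the two groups are $\mathbb H$ and $\mathbb H^\times$. For $\mathfrak{sp}(p,p)$, use the form $2\operatorname{Re}(\bar t_1t_2)+\langle u,u\rangle$. Then $s$ is imaginary, $\phi=-\langle a,\cdot\rangle$ and $2\operatorname{Re}s_0=\langle a,a\rangle$. So the groups are $\operatorname{Im}\mathbb H$ and $\mathrm{Sp}(1)$. In all cases, if $a\notin y$ and $y\not\subset\ker\phi$, the orbit closure of $y$ is the line determined by $y\cap\ker\phi$ and $y+a\mathbb H$. ∎

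Let $\Lambda$ be the closure of the set of normal flags. By compactness, every point of $\partial\Omega$ lies in some $X_\zeta$ with $\zeta\in\Lambda$. Passing to limits in Proposition 7, each $\zeta\in\Lambda$ satisfies
$$\Omega^*\cap X^*_\zeta\ne\emptyset,\qquad\Omega\subset U_\zeta,\qquad F_\zeta:=\pi_\zeta(\Omega)\subset\overline\Omega.$$
If $\zeta,\zeta'\in\Lambda$ are opposite, then $F_{\zeta'}\subset\overline\Omega\cap U_\zeta$, so $\pi_\zeta(F_{\zeta'})\subset\overline{F_\zeta}$. By symmetry,
$$\pi_\zeta\big(\overline{F_{\zeta'}}\big)=\overline{F_\zeta}.\tag{7}$$

**Lemma 9.** *Let $\zeta'$ be a normal flag and $\zeta\in\Lambda$. If $X_\zeta$ meets $\pi_{\zeta'}^{-1}(F_{\zeta'})$, then $\zeta$ and $\zeta'$ are opposite.*

*Proof.* Let $z$ be a common point and take $\xi\in\Omega^*\cap X^*_\zeta$. It is not transverse to $z$. If $\xi$ were in $X^*_{\zeta'}$, it would be fixed by $N_{\zeta'}$, and so transverse to no point of the fibre $N_{\zeta'}z$. But that fibre meets $\Omega$. By Proposition 7, $\xi$ is therefore transverse to $\pi_{\zeta'}(z)$. Apply Lemma 6(c). ∎

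Now let $\eta_0,\eta_\infty$ be normals whose flags $0,\infty$ are opposite. Put $F=F_\infty$ and use the product $S\times X_\infty\subset X$ from (4). By (7), if $\zeta\in\Lambda$ is opposite to both $0$ and $\infty$, then $T_0\overline F=\overline F$.

**Step 1. We have $\Omega\cap(S\times X_\infty)=D\times F$ for a nonempty open set $D\subset S$.**

The intersection is nonempty by the first paragraph of the proof of Proposition 7, and it lies in $S\times F$. As $F$ is connected, it suffices to rule out a point $z=(s,y)\in\partial\Omega$ with $y\in F$ and $X_s\cap\Omega\ne\emptyset$. For such a point, $s\ne0,\infty$.

Choose $\zeta\in\Lambda$ with $z\in X_\zeta$. By Lemma 9 it is opposite to $\infty$, so $\pi_\zeta(\infty,y)=z$. It is not opposite to $s$, since $X_s$ meets $X_\zeta$. Both $\mathfrak z_s$ and $\mathfrak z_\zeta$ lie in the abelian algebra $\mathfrak n_z$. So $\exp\mathfrak z_s$ fixes $\zeta$ and $z$, and it is transitive on $S\setminus\{s\}$. It follows that $S_\zeta=S\setminus\{s\}$ and $T_0y=y$.

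Case (i) of Lemma 8 is impossible, since $X_s$ meets $\Omega\subset U_\zeta$. So we are in case (ii) with group $\mathbb R^m$. Thus $T_0$ is a nontrivial unipotent transformation that fixes $y$ and preserves $\overline F$.

Now $X_\infty$ is a flag manifold of a simple factor of the Levi subgroup of $\infty$, and $T_0$ is induced by this factor. The set $X_\infty\cap\mathbb A_{\xi_0}$ is an affine chart of $X_\infty$ containing $\overline F$. So the component of $y$ in the interior of $\overline F$ is a proper domain with a noncompact point stabilizer. This contradicts (F4).

**Step 2. Some $\zeta\in\Lambda$ is opposite to both $0$ and $\infty$ and satisfies Lemma 8(ii).**

The equation $\pi_\infty\pi_0(z)=\pi_\infty(z)$ holds on no nonempty open set. Otherwise the vector fields of the nilradicals of both $0$ and $\infty$ would be tangent there to the fibres of $\pi_\infty$. They generate $\mathfrak g$, so $X_\infty$ would be a point, contrary to $\alpha\perp\theta$.

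Fix $y\in F$ and $s_1\in D$. The line $S\times\{y\}$ contains a point $(s_2,y)\notin\overline\Omega$. Since $m\ge2$, we can join $s_1$ to $s_2$ in $S\setminus\{0,\infty\}$ by a path $u_ts_1$, with $u_t\in\exp\mathfrak z_\infty$. The path $u_t(s_1,y)$ stays in the open set
$$O=\pi_0^{-1}(F_0)\cap\pi_\infty^{-1}(F_\infty).$$
Choose $z\in\Omega$ with $\pi_\infty\pi_0(z)\ne\pi_\infty(z)$, so close to $(s_1,y)$ that the path $u_tz$ stays in $O$ and ends outside $\overline\Omega$. This path contains a point $z'=u_tz\in\partial\Omega$.

Take $\zeta\in\Lambda$ with $z'\in X_\zeta$. By Lemma 9 it is opposite to $0$ and $\infty$. For $s=u_t\cdot0$ we have $z'\in U_s$ and $\pi_\infty\pi_s(z')\ne\pi_\infty(z')$. In case (i), Lemma 6(b) would give $s\in S_\zeta$. Then $T_s$ sends $\pi_\infty\pi_s(z')$ to $\pi_\infty(z')$, so it is not the identity. Hence (ii) holds.

**Step 3. The set $D$ lies in an open round ball $\mathbb B\subset S$ with $0,\infty\in\partial\mathbb B$.**

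With $\zeta$ from Step 2, let
$$\Sigma=\{s\in S_\zeta:T_s\overline F\subset\overline F\}.$$
This is a closed submonoid of the connected group $S_\zeta$, whose identity is $\infty$. It is not the whole group, because $\overline F$ contains no line. By Step 1 and (7), it contains $D\cap S_\zeta$. The point $0$ is a unit of $\Sigma$.

The normal $\eta_\infty$ shows that, near $\infty$, the set $D$ contains one side of a smooth hypersurface through $\infty$. So $\exp(tY)\in\Sigma$ for every $Y$ in an open half-space of the Lie algebra of $S_\zeta$, first for small $t>0$ and then for all $t>0$. Hence $\Sigma$ contains the exponential of the closed half-space. The bounding hyperplane is then the Lie algebra of the closed group of units of $\Sigma$.

This excludes $\mathrm{Sp}(1)$, whose Lie algebra has no subalgebra of codimension one. For $\mathbb H^\times$, the hyperplane must be $\operatorname{Im}\mathbb H$. For $\mathbb C^\times$ it must be $i\mathbb R$, because the exponential maps any other half-plane onto $\mathbb C^\times$.

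So $\Sigma$ contains $\{|\lambda|\le1\}$, or $\{|\lambda|\ge1\}$, or a closed half-space of $\mathbb R^m$. Each of these is a maximal proper submonoid. Therefore $\Sigma=\overline{\mathbb B}\cap S_\zeta$ for a round ball $\mathbb B$, and the units of $\Sigma$ lie on $\partial\mathbb B$. This proves Step 3.

**Step 4. Conclusion.**

Reflection in $\partial\mathbb B$ induces an involution $\sigma$ of the Lie algebra $\mathfrak{so}(m+1,1)$ of $G_{0\infty}$, preserving $B$. The flow of any $\sigma$-fixed element keeps $0$ and $\infty$ on $\partial\mathbb B$, hence outside $D$. So $\eta_0$ and $\eta_\infty$ annihilate the fixed algebra, and both lie in the $(-1)$-eigenspace of $\sigma$.

On $\mathfrak z_\infty$ the map $\sigma$ is an orthogonal reflection, so it fixes $\mathfrak i(\eta_\infty)$. Therefore $B(\mathfrak i(\eta_\infty),\eta_0)=0$. For normals whose flags are not opposite, this equality is automatic. By (2), $\mathfrak i(\eta)\subset\mathfrak h$ for every normal $\eta$. Corollary 5 completes the proof of Theorem A. ∎

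## 8. Proof of Theorem B

By Theorem A we may assume that $X$ is exceptional. The unipotent radical then has step at most two, so each chart has a canonical affine structure. Suppose $\Omega$ is bounded and convex in $\mathbb A_{\xi_0}$.

Let $\eta$ be a normal at $x$. By Lemma 1, there are $h_n\in H$ such that $h_n\xi_0$ converges to some $\xi\in\Omega^*$ not transverse to $x$. The set $\overline\Omega$ is convex in each chart $\mathbb A_{h_n\xi_0}$, and segments vary continuously with the chart. So $\overline\Omega\cap\mathbb A_\xi$ is convex. Hence its interior $\Omega$ is convex in $\mathbb A_\xi$.

*Projective spaces of dimension at least two over $\mathbb C,\mathbb H,\mathbb O$.* We obtain translations from convexity, as in Frankel's method [F]. By Lemma 2, we may take $x=[\lambda]$, $\xi=[-s_\beta\lambda]$ and $\eta\in\mathfrak g_\beta$. The sphere $G_\beta x$ is the union of $x$ and the linear subspace $\mathfrak g_\beta$ of $\mathbb A_\xi$. The domain contains a round ball of this sphere tangent to $\ker\eta$ at $x$. In the chart, this ball is a half-space of $\mathfrak g_\beta$ with boundary parallel to $\mathfrak i(\eta)$.

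An open convex set containing an affine subspace is invariant under translations along that subspace. So $\mathfrak i(\eta)\subset\mathfrak h$, and Corollary 5 applies.

*Conformal spheres.* Here $\xi=x$, and $\Omega$ contains a half-space of $\mathbb A_x$. Being convex and not dense, it is a half-space, that is, a round ball.

*Other groups of real rank one.* Again $\xi=x$. Take $x=[E]$, with coordinates $\exp(u+w)[-E]$ on $\mathbb A_x$, where $u\in\mathfrak g_1$ and $w\in\mathfrak g_2$. By convexity, $\Omega$ lies in a half-space $\{\ell_1(u)+\ell_2(w)>c\}$. For $n\in N$ and nonzero $Y\in\mathfrak g_1\cup\mathfrak g_2$, the set
$$n\exp(\mathbb RY)[-E]\cup\{x\}$$
is a smooth circle, being an orbit of a subgroup locally isomorphic to $\mathrm{SL}_2(\mathbb R)$. Its tangent at $x$ is $\operatorname{Ad}(n)\kappa Y$. If the circle avoids $\Omega$, then $\eta$ kills this tangent.

Suppose $\ell_2\ne0$, and let $0\ne Y\in\mathfrak g_1$. Since $[\mathfrak g_1,Y]=\mathfrak g_2$, we can choose $u$ with $\ell_1(Y)+\frac12\ell_2([u,Y])=0$. Then choose $w$ with $\ell_1(u)+\ell_2(w)<c$. The circle for $n=\exp(u+w)$ avoids $\Omega$. So $\eta$ kills $\mathfrak g_{-1}$.

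Suppose $\ell_2=0$, and let $0\neq Y\in\mathfrak g_2$. The circles for $n=\exp u$ with $\ell_1(u)<c$ avoid $\Omega$. So $\eta$ kills $\kappa Y+[u,\kappa Y]$ for an open set of $u$, and hence kills $[\mathfrak g_1,\kappa Y]=\mathfrak g_{-1}$.

Thus every normal annihilates a bracket-generating distribution. As in Proposition 3, this is impossible, so these spaces contain no convex almost-homogeneous domain. ∎

## 9. Proof of Proposition C

In $\mathbb{RP}^n$ with $n\ge2$, take a simplex. In a conformal sphere of dimension at least two, take a component of the domain of discontinuity of a non-Fuchsian quasi-Fuchsian deformation of a cocompact hyperbolic lattice. Such deformations exist in every dimension, by bending [JM].

For the other groups of real rank one, take $\{\exp(u+w)[-E]:\ell(u)>0\}$, where $\ell$ is a nonzero linear form on $\mathfrak g_1$. Its complement has nonempty interior, so it is proper. It is homogeneous under the dilations together with $\exp(\ker\ell+\mathfrak g_2)$. It is not standard, because $X$ is not a Nagano space.

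Finally, in $\mathbb{KP}^n$ with $\mathbb K\ne\mathbb R$ and $n\ge2$, take
$$\Omega_Q=\{(z,w)\in\mathbb K^{n-1}\times\mathbb K:\operatorname{Re}w>Q(z)\},$$
where $Q$ is a positive definite real quadratic form. Such quadrics are familiar in complex convexity; see [Ba]. The domain is proper, since it lies in the standard domain $\{\operatorname{Re}w>\varepsilon|z|^2\}$ for small $\varepsilon>0$.

Every real linear form in $z$ can be written $\operatorname{Re}\sum c_iz_i$. So $\Omega_Q$ is homogeneous under the maps $(z,w)\mapsto(tz,t^2w)$ and suitable collineations $(z,w)\mapsto(z+a,\ w+\sum c_iz_i+b)$.

Choose $Q$ so that $Q(z_1,0,\dots,0)$ is not a multiple of $|z_1|^2$. Then some projective line meets $\Omega_Q$ in an ellipsoid that is not round. Every line section of a standard domain is round, so $\Omega_Q$ is not standard. ∎
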